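# Confluence of geodesics for exponential metrics of log-correlated fields in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that geodesics coalesce in the analogue of the Liouville quantum gravity (LQG) metric on $\mathbb R^d$, for every $d\ge2$ and throughout the subcritical phase. We obtain confluence at typical points, and strong confluence for all geodesics simultaneously with a polynomial rate. It follows that the geodesic frame has dimension one and that the $(d+1)$-star points have dimension at least $d$. In place of planarity we use the Lipschitz-function method of Bhatia, Gwynne and Harper, together with two counting arguments.

## 1. Introduction

### Setting

Let $d\ge2$. Let $h$ be the whole-space log-correlated Gaussian field on $\mathbb R^d$, with spherical averages $h_r(z)$. A *weak exponential metric* [CZ], with parameters $\xi>0$ and $Q>\sqrt{2d}$, is a measurable map $h\mapsto D_h$ into metrics inducing the Euclidean topology. It satisfies the following axioms, the first four also for $h$ plus a continuous function.

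1. $D_h$ is a length metric.
2. The internal metric on an open set $U$ is determined by $h|_U$.
3. Almost surely $D_{h+f}=e^{\xi f}\cdot D_h$ for all continuous $f$. Here $\omega\cdot D$ is the metric obtained by weighting $D$-length by $\omega$.
4. $D_{h(\cdot+z)}=D_h(\cdot+z,\cdot+z)$ almost surely, for each $z$.
5. Put $w(z,r)=r^{\xi Q}e^{\xi h_r(z)}$. The metrics $D_{z,r}=w(z,r)^{-1}D_h(z+r\,\cdot,z+r\,\cdot)$, $r>0$, are tight in the local uniform topology, and every subsequential limit is a continuous metric.

This form of Axiom 5 is [CZ, Theorem 1.6]. Ding, Gwynne and Zhuang [DGZ] proved tightness of the natural approximating metrics in the subcritical phase. Contreras Hip and Zhuang [CZ, Theorem 1.3] proved that the subsequential limits are weak exponential metrics. For $d=2$ one obtains the $\gamma$-LQG metric, $\gamma\in(0,2)$. We fix any weak exponential metric and write $D=D_h$.

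### Previous results

In the plane, confluence at a typical point was proved by Le Gall [LG] for the Brownian map and by Gwynne and Miller [GM] for LQG; see also [GPS]. Strong confluence, which concerns all geodesics at once, was proved for the Brownian map by Miller and Qian [MQ], with a near-linear rate. Bhatia and Kavvadias [BK] proved it for all $\gamma$ without a rate, and stated a polynomial rate as expected [BK, Remark 3]. Bhatia, Gwynne and Harper [BGH] showed that the 3-star points of LQG have dimension at least 2.

These confluence proofs trap geodesics between other curves, which requires planarity. For $d\ge3$, moment bounds, Hölder exponents and a KPZ relation are known [CZ], but to our knowledge no form of confluence is. Confluence at typical points is known in all dimensions for a different model, the Poisson roads metric, whose geodesics follow a built-in countable set of roads [BCK].

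### New results

**Theorem 1 (confluence at a typical point).** Fix $z\in\mathbb R^d$. Almost surely, for every neighbourhood $U$ of $z$ there are a neighbourhood $V$ of $z$ and a nontrivial arc contained in every geodesic from $V$ to $\mathbb R^d\setminus U$.

In particular, all the functions $D(\cdot,a)-D(\cdot,a')$ with $a,a'\notin U$ are constant on $V$. By Fubini, the non-constancy sets of all distance differences are almost surely Lebesgue-null.

**Theorem 2 (strong confluence with a rate).** There is a deterministic $b>0$ such that the following holds almost surely, for every bounded set $U$ and all sufficiently small $\varepsilon$. Let $P:[0,L]\to U$ be any unit-speed geodesic, and let $P'$ be any geodesic passing within $D$-distance $\varepsilon$ of every point of $P$. Then
$$P[\varepsilon^b,L-\varepsilon^b]\subset P'.$$

The *geodesic frame* is the union of all geodesics with their endpoints removed. A *$k$-star* is the starting point of $k$ nontrivial geodesics that are otherwise pairwise disjoint.

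**Theorem 3.** Almost surely, the geodesic frame is covered by countably many geodesics, so it has $D$-Hausdorff dimension 1. Almost surely, the $(d+1)$-stars in every nonempty open set have positive $d$-dimensional Hausdorff measure with respect to $D$.

All three theorems are new for $d\ge3$. For $d=2$ and $\gamma\ne\sqrt{8/3}$, the rate in Theorem 2 is new and gives the statement expected in [BK].

### Method

The key idea of [BGH] is to map a set by a Lipschitz function built from distances. Topology shows that the image is large, and the Lipschitz bound converts this into metric information. We use this idea to join paths that cannot be forced to cross (Proposition 3.2), to drive a geodesic through a bottleneck (Lemma 4.2), and to produce stars (Section 7).

Our counting arguments are in the spirit of the local modifications of van den Berg and Kesten [vdBK] and the bump-function counting of Ding and Gwynne [DG]. An attraction property of geodesics was used in planar first passage percolation in [DEP].

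## 2. Preliminaries

We write $|\cdot|$ for the sup norm and $B(z,r)$ for the closed cube of radius $r$. We use $\operatorname{diam}$ for diameter in this norm and $\operatorname{diam}_D$ for $D$-diameter. A *continuum* is a compact connected set. Geodesics have unit speed. Events defined by quantifying over paths are understood in the completed probability space. Constants $C,c>0$ may change from line to line.

### Tightness and uniformity

Axioms 4 and 5 give the following.

**(T)** For every compact set and every $\kappa>0$ there are increasing functions $m_\pm:(0,\infty)\to(0,\infty)$, with $m_+(0+)=0$, such that for each $z,r$, with probability at least $1-\kappa$,
$$m_-(|u-v|)\le D_{z,r}(u,v)\le m_+(|u-v|)$$
for all distinct $u,v$ in that set.

Since $w(0,r)\to\infty$ in probability as $r\to\infty$, so does $D(B(0,r),\partial B(0,2r))$. Hence closed $D$-balls are compact and geodesics exist.

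We do not assume exact scale invariance. However, $D^{(r)}_h=r^{-\xi Q}D_{h(\cdot/r)}(r\,\cdot,r\,\cdot)$ is a weak exponential metric satisfying (T) with the same functions, and $D_{z,r}$ has the law of $e^{-\xi h_1(0)}D_h^{(r)}$. The constants in Sections 3 and 4 depend on the metric only through $d,\xi,Q$ and (T). They are therefore uniform over the metrics $D^{(r)}$.

### White noise and shifts

Put $r_j=100^{-j}$ and $\Lambda_j=r_j\mathbb Z^d$. Fix a smooth radial $\mathfrak K\ge0$, supported in the unit ball, with $\int\mathfrak K^2=1$. For a white noise $W$, let
$$X_j(p)=\int_{r_{j+1}}^{r_j}\!\int\mathfrak K\Big(\frac{p-y}t\Big)t^{-(d+1)/2}\,W(dy,dt).$$
We realize the field as $h=\sum_{j<0}(X_j-X_j(0))+\sum_{j\ge0}X_j$; see [DGZ, Remark 1.4]. The additive constant does not affect geodesics. For $k\ge0$ put
$$H_k=\sum_{j\ge k}X_j,\qquad G_k=h-H_k,\qquad \mathcal F_k=\sigma(X_j:j<k).$$
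The function $G_k$ is smooth and $\mathcal F_k$-measurable. The field $H_k$ is independent of $\mathcal F_k$, and $H_k(r_k\,\cdot)$ has the law of $H_0$.

The spectral density of $H_0$ is $\int_0^1t^{d-1}|\hat{\mathfrak K}(t\zeta)|^2dt\ge c(1+|\zeta|)^{-d}$. Its Cameron–Martin norm therefore satisfies $\|\phi\|^2\le C\int(1+|\zeta|)^d|\hat\phi|^2$. Let $\phi\in C_c^\infty$. By the Cameron–Martin theorem and Cauchy–Schwarz,
$$\mathbb P(h+\phi\in E)\le e^{\|\phi\|^2/2}\,\mathbb P(h\in E)^{1/2}.\tag{2.1}$$
Truncating the lognormal density at $M$ gives, for $0\le Y\le1$ and $\|\phi\|^2\le V\le\log M$,
$$\mathbb E\,Y(h)\le M\,\mathbb E\,Y(h+\phi)+e^{-(\log M)^2/(8V)}.\tag{2.2}$$
Summing (2.2) gives our counting principle.

**Lemma 2.1.** Let $(F_\pi,\phi_\pi)_{\pi\in\Pi}$ be finitely many events and shifts, with $\|\phi_\pi\|^2\le V\le\log M$. Suppose that almost surely at most $n$ indices satisfy $h-\phi_\pi\in F_\pi$. Then
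$$\sum_\pi\mathbb P(F_\pi)\le Mn+|\Pi|\,e^{-(\log M)^2/(8V)}.$$

For a closed cube $q$, let $\chi_q$ be a translate and dilate of a fixed smooth $[0,1]$-valued function, equal to 1 on $q$ and supported in the concentric cube $3q$. For cubes of sides $\sigma'\le\sigma\le1$ we have $|\hat\chi_q|\le C\sigma^d(1+\sigma|\zeta|)^{-3d}$ and $|\hat\chi_{q'}|\le C\sigma'^d$. Hence $|\langle\chi_q,\chi_{q'}\rangle|\le C(\sigma'/\sigma)^d$. For a family with $J$ different dyadic sides, all at most 1, and at most $n$ cubes of each side, this gives
$$\Big\|\sum_q\chi_q\Big\|^2\le Cn^2J.\tag{2.3}$$

### Uniqueness of geodesics

The following argument is standard in the plane [DDG, Lemma 4.2].

**Lemma 2.2.** (i) For fixed $x,y$ there is almost surely a unique geodesic $\Gamma_{x,y}$ between them.

(ii) Fix $x_i,y_i,t_i$ for $i=1,2$, and put $\Gamma_i=\Gamma_{x_i,y_i}$. Almost surely, if both points $\Gamma_i(t_i)$ are defined, all geodesics between them have the same trace outside $\Gamma_1\cup\Gamma_2$.

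*Proof.* Fix an open rational ball $O$ and a smooth $\chi\ge0$ with $\{\chi>0\}=O$. Call $u\in\mathbb R$ *critical* if, for $h+u\chi$, one geodesic between the two points meets $O$ and another avoids it. In (ii), also require that the $\Gamma_i$ for this field are unique and avoid $O$.

Suppose $u<u'$ are both critical. The two points are then the same for both fields. So is their distance, since it is attained by paths avoiding $O$. But the $u'$-geodesic meeting $O$ is strictly shorter at $u$, a contradiction.

Thus at most one $u$ is critical. By Fubini and absolute continuity, $0$ is almost surely not critical. Take a union over $O$. ∎

## 3. Regular points on every continuum

Call events $E(j,z)$, for $j\ge0$ and $z\in\Lambda_j$, *local* if $E(j,z)$ is determined by $h-h_{r_j}(z)$ on the interior of $B(z,10r_j)$. Write $k'=k+2\lceil2\log_2k\rceil$. A *$k$-anchor* is a point $o$ such that, for every $j\ge k'$, the event $E(j,z_j)$ holds for some $z_j\in\Lambda_j\cap B(o,3r_j)$.

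**Lemma 3.1.** There is $\kappa_0>0$ with the following property. Suppose the events $E(j,z)$ are local and each has probability at least $1-\kappa_0$. Then, with probability at least $1-C_Re^{-ck^2}$, every continuum in $B(0,R)$ of diameter at least $r_k$ contains a $k$-anchor.

*Proof.* Put
$$[f]_{j,z}=\max_{1\le|\mathbf a|_1\le d}\ r_j^{|\mathbf a|_1}\sup_{B(z,11r_j)}|\partial^{\mathbf a}f|.$$
The laws of $[X_j]_{j,z}$ and $[G_j]_{j,z}$ do not depend on $(j,z)$ and have Gaussian tails. Let $N=401^{2d}$ and $\kappa=1/(8N)$. Choose $M_0\ge1$ so that each of these variables exceeds $M_0$ with probability at most $\kappa/2$.

*Conditioning on the coarse field.* Write $\mathbb P(E(j,z)^c\mid\mathcal F_j)=\psi(G_j)$. Suppose $[g]_{j,z},[g']_{j,z}\le M_0$. On $B(z,10r_j)$, the function $g-g'$ agrees up to a constant with a function of bounded Cameron–Martin norm for $H_j$. As in (2.1), $\psi(g)\le C\psi(g')^{1/2}$. Some such $g'$ has $\psi(g')\le2\kappa_0$. So for small $\kappa_0$ we have $\psi(g)\le\kappa/2$ whenever $[g]_{j,z}\le M_0$.

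Call the cell $(j,z)$ *tame* if $[X_j]_{j,z}\le M_0$ and, in addition, either $E(j,z)$ holds or $[G_j]_{j,z}>M_0$. Given $\mathcal F_j$, it is tame with probability at least $1-\kappa$.

*Recursion.* The *children* of $(j,z)$ are the cells $(j+1,z')$ with $|z'-z|\le2r_j$. Two children are *far* if their centres are more than $24r_{j+1}$ apart. A cell is *$0$-bad* if it is not tame. It is *$(n+1)$-bad* if it is not tame or has two far $n$-bad children. It is *bad* if it is $n$-bad for some $n$.

These events increase with $n$. Given $\mathcal F_j$, they depend only on the noise in $B(z,12r_j)\times(0,r_j]$. Far children are therefore conditionally independent given $\mathcal F_{j+1}$. Let $p_n$ be the supremum over cells of $\operatorname{ess\,sup}\mathbb P(n\text{-bad}\mid\mathcal F_j)$. Then $p_{n+1}\le\kappa+Np_n^2$, so $p_n\le2\kappa$ for all $n$.

Call bad cells *$0$-blocked*, and call a cell *$(n+1)$-blocked* if it has two far $n$-blocked children. The same recursion bounds the probability of being $n$-blocked by $(2N\kappa)^{2^n}=4^{-2^n}$.

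Put $m=\lceil2\log_2k\rceil$. Outside an event of probability $C_Re^{-ck^2}$, no cell $(k,z)$ with $z\in B(0,R+1)$ is $m$-blocked, and $[G_{k+m}]_{k+m,z}\le k$ for all $z\in\Lambda_{k+m}\cap B(0,R+1)$.

*Descent.* Let $Z$ be a continuum as in the statement. If $j\ge k$ and $Z$ meets $B(z,r_j)$ at $p$, then $Z$ has a point at distance $r_j/2$ from $p$. Thus $Z$ meets $B(z',r_{j+1})$ for each of two far children.

We can therefore choose successive children $(j,z_j)$, $j\ge k$, with $B(z_j,r_j)$ meeting $Z$, such that the cell is not $(k+m-j)$-blocked for $j\le k+m$ and is not bad for $j\ge k+m$. The centres converge to some $o\in Z$, and $|o-z_j|\le3r_j$. For $j\ge k+2m$,
$$[G_j]_{j,z_j}\le100^{-m}k+M_0\sum_{i\ge1}100^{-i}\le M_0.$$
Tameness now gives $E(j,z_j)$. ∎

Fix
$$\omega_*=2^{3\cdot4^d},\qquad \beta=\frac1{250\,\omega_*},\qquad \Psi(r)=\exp\big((\log r^{-1})^{3/4}\big).$$
Given $\theta\in(0,\frac12)$, call $o$ *$s$-regular* if, whenever $0<D(o,p)\le s$,
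$$u,v\in B(o,2|p-o|),\quad|u-v|\le\theta|p-o|\quad\Longrightarrow\quad D(u,v)\le\beta D(o,p).\tag{3.1}$$

**Proposition 3.2.** There are $\theta\in(0,\frac12)$, $A>1$ and $c>0$ such that, for each $R$ and small $r_*$, the following event $\mathcal G(R,r_*)$ has probability at least $1-C_Rr_*^c$.

For every $p\in B(0,R)$ and $r\le r_*$ there is $w>0$ such that all continua $Z,Z'\subset B(p,r)$ of diameter at least $r/100$ satisfy:

- **(a)** $\operatorname{diam}_DZ\ge w/\Psi(r)$;
- **(b)** $Z$ contains a $(w/\Psi(r))$-regular point;
- **(c)** $D(Z,Z')\le\Psi(r)w$.

Moreover, for $u\in B(0,R)$ and all $v$:

- **(d)** $D(u,v)\ge\min(|u-v|,r_*)^A$, and $D(u,v)\le|u-v|^{1/A}$ if $|u-v|\le r_*$.

Estimates related to (c) and (d) appear in [DGZ, CZ]. We prove the uniform versions we need.

*Proof.* Let $E(j,z)$ be the event that, for all $u\in B(z,8r_j)$,

- $D(u,v)\ge a_0w(z,r_j)$ whenever $|u-v|\ge r_{j+1}$;
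- $D(u,v)\le\beta a_0w(z,r_j)$ whenever $|u-v|\le\theta r_j$.

These events are local. By (T), they have probability at least $1-\kappa_0$ if first $a_0$ and then $\theta$ are small.

Fix $Q'\in(\sqrt{2d},Q)$. With probability at least $1-C_Rr_*^c$, the following hold in $B(0,R+2)$ for every $k$ with $r_k\le r_*$:

- the conclusion of Lemma 3.1;
- $|h_{r_k}(z)|\le Q'\log r_k^{-1}$ for $z\in\Lambda_k$;
- $|h_{r_k}(z)-h_{r_{k'}}(z')|\le k^{2/3}$ for $z\in\Lambda_k$ and $z'\in\Lambda_{k'}$ with $|z-z'|\le10^5r_k$.

The last two are union bounds for Gaussians of variance $(1+o(1))\log r_k^{-1}$ and $O(\log k)$, respectively.

We prove (a)–(c) for $p\in B(0,R+1)$ and $r\le4r_*$. Choose $k$ with $r_k\le r/100<r_{k-1}$. Put $w=w(z,r_k)$, where $z\in\Lambda_k$ is nearest to $p$. Then $r^C\le w\le r^c$. For each $k$-anchor $o\in B(p,r)$,
$$w_o:=w(z_{k'},r_{k'})=we^{O(k^{2/3})}.$$

*Parts (a) and (b).* The continuum $Z$ contains an anchor $o$ and a point at distance at least $r/200$ from $o$. This gives (a).

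If $0<D(o,p')<a_0w_o$, then $r_{j+1}\le|p'-o|<r_j$ for some $j\ge k'$. The two conditions in $E(j,z_j)$ then give (3.1) for $p'$. This proves (b).

*Part (c).* Let $\mathcal O$ be the set of anchors in $B(p,r)$, and consider the 1-Lipschitz function $f=D(Z,\cdot)$. For $0<t<D(Z,Z')$, the level set $\{f=t\}$ separates $Z$ from $Z'$ in $B(p,r)$. A cube has the Phragmén–Brouwer property: if a closed subset separates two points, so does one of its components [W, Chapter II]. Let $Z_t$ be such a component.

We have $\operatorname{diam}Z_t\ge r/100$. Otherwise $Z_t$ lies in a cube of side less than $r/100$. The complement of that cube in $B(p,r)$ is connected, as $d\ge2$, and it meets both $Z$ and $Z'$. This contradicts separation.

So $Z_t$ contains an anchor, and $f(\mathcal O)\supset(0,D(Z,Z'))$. Now divide $B(p,r)$ into $k^{O(1)}$ cubes of side at most $\theta r_{k'}$. Those meeting $\mathcal O$ have $D$-diameter at most $we^{O(k^{2/3})}$. Since $f$ is 1-Lipschitz,
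$$D(Z,Z')\le k^{O(1)}e^{O(k^{2/3})}w\le\Psi(r)w.$$

*Part (d).* The lower bound follows from (a), applied to an initial piece of a geodesic from $u$ to $v$.

For the upper bound, put $r=|u-v|$. Take a geodesic from $u$ to $\partial B(u,4r)$, and let $t_i$ be its first hitting time of $\partial B(u,2^{2-i}r)$. Apply (c) to its pieces on $[t_{i+3},t_{i+2}]$ and $[t_{i+1},t_i]$. This gives $t_{i+1}-t_{i+2}\le C(2^{-i}r)^c$, and hence $t_1\le Cr^c$.

Do the same from $v$, and join the two initial pieces using (c) in $B(u,4r)$. We get $D(u,v)\le Cr^c$. Take $A$ large. ∎

## 4. A typical geodesic attracts all nearby geodesics

Fix $x\ne y$ and $R$. Put $\Gamma=\Gamma_{x,y}$, $L=D(x,y)$ and $\Omega=\{L\le R,\ \Gamma\subset B(0,R)\}$. For small $\varepsilon$ let
$$r_*=\varepsilon^{1/(4A)},\qquad \mathcal G_\varepsilon=\Omega\cap\mathcal G(R+1,r_*).$$
On $\mathcal G_\varepsilon$, part (d) gives, for $u\in\Gamma$,
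$$D(u,v)\ge\varepsilon\ \Rightarrow\ |u-v|\ge\varepsilon^A,\qquad D(u,v)\le\varepsilon^{1/2}\ \Rightarrow\ |u-v|\le r_*^2.\tag{4.1}$$
Every factor $\Psi$ in this section is thus $\varepsilon^{-o(1)}$.

### Almost shortest paths stay close to Γ

Fix $\nu\in(0,\frac1{12}]$. Call $t\in[0,L]$ *$\delta$-pinned* if every path from $x$ to $y$ of length at most $L+4\delta$ passes within $D$-distance $\delta\varepsilon^{-\nu}$ of $\Gamma(t)$.

**Lemma 4.1.** Let $\varepsilon$ be small and $\varepsilon\le\delta\le\varepsilon^{3/4}$. On $\mathcal G_\varepsilon$, outside an event of probability $\varepsilon^{\nu/10}$, the times that are not $\delta$-pinned have measure at most $\varepsilon^{\nu/10}$.

*Proof.* Put $T=\delta\varepsilon^{-\nu/2}$. Consider the cubes $q=B(z,2\sigma)$, with $\sigma\in[\varepsilon^A,\frac14]$ dyadic and $z\in\sigma\mathbb Z^d\cap B(0,R+1)$. Let $L_q\ge L$ be the infimum of the lengths of paths from $x$ to $y$ avoiding $3q$. Set
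$$\ell_q=\int_0^L\chi_q(\Gamma(t))\,dt,\qquad Y_q=\ell_q\,\mathbf 1\{L\le R,\ \ell_q\ge T,\ L_q\le L+4\delta\}.$$
Put $Y_q=0$ if the geodesic is not unique.

Write $L(u),\ell_q(u),Y_q(u)$ for these quantities in the field $h+u\chi_q$. The quantity $L_q$ does not depend on $u$. Using each geodesic as a competitor for the other field gives, for $0\le u<u'\le1$,
$$L(u)\le L(u')-c(u'-u)\ell_q(u'),\qquad L(u')\le L(0)+Cu'\ell_q(0).$$
Taking $u=0$ shows that $\ell_q(u')\le C\ell_q(0)$. If $Y_q(u)$ and $Y_q(u')$ are both positive, then $L(u),L(u')\in[L_q-4\delta,L_q]$, so $u'-u\le C\delta/T$. Therefore
$$\int_0^1Y_q(u)\,du\le C\varepsilon^{\nu/2}\,\ell_q(0)\,\mathbf 1\{L(0)\le R\}.$$

We have $\sum_q\ell_q\le CL\log\varepsilon^{-1}$, and there are polynomially many cubes. Apply (2.2) to $Y_q/R$ with $M=\varepsilon^{-\nu/10}$, and average over $u$. This gives $\mathbb E\sum_qY_q\le\varepsilon^{\nu/3}$. By Markov's inequality, $\sum_qY_q\le\varepsilon^{\nu/5}$ outside an event of probability $\varepsilon^{\nu/10}$.

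Now work on $\mathcal G_\varepsilon$. Suppose $t\le L-T$ is not pinned, as witnessed by a path $P$. Let $\rho$ be the radius of $\Gamma[t,t+T]$ about $\Gamma(t)$. Choose $q=B(z,2\sigma)$ with $\sigma\in[\rho,2\rho)$ and $|z-\Gamma(t)|\le\sigma$. Then $\Gamma[t,t+T]\subset q$ and $3q\subset B(\Gamma(t),14\rho)$.

If $P$ met $3q$, parts (a) and (c) in $B(\Gamma(t),20\rho)$ would give
$$D(P,\Gamma(t))\le T+\Psi^2T\le\delta\varepsilon^{-\nu}.$$
So $P$ avoids $3q$. Hence $Y_q=\ell_q$, while $\chi_q(\Gamma(t))=1$. The unpinned times therefore have measure at most $T+\sum_qY_q$. ∎

### An hourglass

The next lemma is deterministic. Given $[a-s,a+s]\subset[0,L]$ and $o=\Gamma(a)$, define the *wall*
$$\mathcal W_a=\{p:\ \varepsilon/2\le D(o,p)\le s,\quad D(p,\Gamma)>\beta D(o,p)\}.$$
Let $\omega:\mathbb R^d\to[1,\omega_*]$ be continuous, with $\omega=1$ on $\Gamma$ and $\omega\ge2$ on $\mathcal W_a$. Put $D'=\omega\cdot D$. Call a $D'$-geodesic *$\rho$-aligned* if it has points $p_\pm$ such that
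$$D'(p_\pm,\Gamma(b_\pm))\le\rho/25\quad\text{for some }b_\pm\text{ with }\pm(b_\pm-a)\in[\rho,2\rho].$$

**Lemma 4.2.** Every $(s/5)$-aligned $D'$-geodesic passes within $D'$-distance $\varepsilon/25$ of $\Gamma[a-s,a+s]$.

*Proof.* It suffices to show that $\rho$-aligned implies $(\rho/2)$-aligned when $\varepsilon\le\rho\le s/5$.

Let $P$ be the segment between $p_-$ and $p_+$. Its $D'$-length is at most $b_+-b_-+2\rho/25$, and its $D$-length is at least $b_+-b_--2\rho/25$. So its $D$-length inside $\mathcal W_a$ is at most $4\rho/25$. The same bounds show that $P$ stays within $D$-distance $5\rho\le s$ of $o$.

The function $f=D(x,\cdot)-a$ is 1-Lipschitz for $D$, so $f(P\cap\mathcal W_a)$ has measure less than $\rho/5$. By connectedness, $f(P)$ contains both intervals $\pm[3\rho/5,4\rho/5]$. Hence there are points $p'_\pm\in P\setminus\mathcal W_a$ with $\pm f(p'_\pm)\in[3\rho/5,4\rho/5]$.

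These points satisfy $\varepsilon/2\le D(o,p'_\pm)\le5\rho$. As they are not in the wall, $D(p'_\pm,\Gamma)\le5\beta\rho$. So there are times $b'_\pm$ with
$$D'(p'_\pm,\Gamma(b'_\pm))\le5\beta\omega_*\rho=\rho/50.$$
Applying $f$ gives $\pm(b'_\pm-a)\in[\rho/2,\rho]$. ∎

### Halving the distance

**Lemma 4.3.** There are $\alpha,c>0$ such that the following holds on $\Omega$, outside an event of probability $C\varepsilon^c$. Suppose a geodesic $P$ passes within $D$-distance $\varepsilon$ of $\Gamma(t_-)$ and $\Gamma(t_+)$. Then $D(P,\Gamma(I))\le\varepsilon/2$ for every interval
$$I=[i\varepsilon^\alpha,(i+1)\varepsilon^\alpha]\subset[t_-+\varepsilon^\alpha,\ t_+-\varepsilon^\alpha],\qquad i\in\mathbb N.$$

*Proof.* We show that a configuration violating the conclusion admits many hourglasses, and that the position of an inserted hourglass can almost be recovered from the modified field.

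We choose $\nu$ small below. Put
$$m=\varepsilon^{1-\nu},\qquad s=\varepsilon^{1-3\nu},\qquad \alpha=\min\big(\nu/100,\ 1/(5A^2)\big).$$
Let $\mathcal G'$ be the intersection of $\mathcal G_\varepsilon$ with the conclusions of Lemma 4.1 for $\delta=\varepsilon$ and $\delta=m$. Fix $I$. Let $E_I$ be the event that some $P,t_-,t_+$ violate the conclusion for this $I$.

**Step 1: many sites.** Call a time $a$ in the middle half of $I$ a *site* if

- $\Gamma(a)$ is $s$-regular;
- $[a+3s,a+4s]$ contains an $\varepsilon$-pinned time;
- each of the intervals $a\pm[s/5,2s/5]$ contains an $m$-pinned time.

Work on $E_I\cap\mathcal G'$ and put $T=s\varepsilon^{-\alpha}$. We first show that every window $[t,t+T]\subset I$ contains a time at which $\Gamma$ is $s$-regular.

Let $r$ be twice the radius of $\Gamma[t,t+T]$ about $\Gamma(t)$. By (d) and the choice of $\alpha$, neither $x$ nor $y$ lies in $B(\Gamma(t),r)$. So the parts of $\Gamma$ before $t$ and after $t+T$ contain arcs in this cube of diameter at least $r/2$. Their $D$-distance is at least $T$. Parts (c) and (b) give a $(T/\Psi^2)$-regular point on $\Gamma[t,t+T]$, and $T/\Psi^2\ge s$.

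The middle half of $I$ contains at least $\varepsilon^{2\alpha}/(5s)$ windows separated by gaps of length $T$. Choose an $s$-regular time in each. A chosen time that is not a site has an interval of length $s/5$ within $4s$ of it consisting of unpinned times of one of the two kinds. These intervals are disjoint, so there are at most $10\varepsilon^{\nu/10}/s$ such times. At least $\varepsilon^{-1/2}$ sites remain, at mutual distance at least $T$.

**Step 2: walls of small cost.** Let $a$ be a site and $o=\Gamma(a)$. Put $r=\max\{|p-o|:D(o,p)\le s\}$, which lies in $[\varepsilon^A,r_*^2]$ by (4.1). Iterating (3.1) shows that $B(o,\theta^jr)$ lies within $D$-distance $\beta^js$ of $o$ for $j\ge1$. Let $J$ be the least integer with $\beta^Js<\varepsilon/2$. Then
$$J\le C\nu\log\varepsilon^{-1},\qquad \mathcal W_a\subset\{p:\theta^Jr<|p-o|\le r\}.$$

Let $\mathcal Q$ consist of the dyadic cubes $q$ that contain some $p\in\mathcal W_a$ and have side in $(\theta|p-o|/4,\ \theta|p-o|/2]$. Then $3q\subset B(p,\theta|p-o|)$. By (3.1), $3q$ misses $\Gamma$ and lies within $D$-distance $2s$ of $o$.

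If $u\in3q$, the side of $q$ lies between $\theta|u-o|/6$ and $\theta|u-o|$. So each point belongs to at most $3\cdot4^d$ of the cubes $3q$. The function $\phi=\xi^{-1}(\log2)\sum_{q\in\mathcal Q}\chi_q$ therefore satisfies
$$1\le e^{\xi\phi}\le\omega_*,\qquad\phi|_\Gamma=0,\qquad e^{\xi\phi}\ge2\text{ on }\mathcal W_a,\qquad\operatorname{supp}\phi\subset\{D(o,\cdot)\le2s\}.\tag{4.2}$$

Let $\rho\in[r,2r)$ be dyadic, and let $z\in\theta^J\rho\,\mathbb Z^d$ be nearest to $o$. Then $D(o,z)<\varepsilon/2$ and
$$\Gamma[a-s,a+s]\subset B(z,2\rho).\tag{4.3}$$

Define a *plan* to be any triple $\pi=(\rho,z,\mathcal Q)$ in which

- $\rho\in[\varepsilon^A,1]$ is dyadic;
- $z\in\theta^J\rho\,\mathbb Z^d\cap B(0,R+1)$;
- $\mathcal Q$ is a set of dyadic cubes, each having a side $\sigma\in[\theta^{J+1}\rho/8,\rho]$ and meeting $B(z,8\sigma/\theta)$.

Define $\phi_\pi$ from $\mathcal Q$ as above. The plans form a deterministic family, and it contains the triple just constructed.

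Given $(\rho,z)$, there are $O(J)$ allowed sides and $O(1)$ allowed cubes of each side. So (2.3) gives $\|\phi_\pi\|^2\le C\nu\log\varepsilon^{-1}$. Also, a given point lies in $B(z,2\rho)$ for at most $e^{CJ}\log\varepsilon^{-1}\le\varepsilon^{-C'\nu}$ plans. The constants $C,C'$ do not depend on $\nu$. For small $\nu$, there are at most $\varepsilon^{-dA-1}$ plans in total.

Let $F_\pi$ be the event that $\Gamma$ is unique, $E_I$ holds, and (4.2) and (4.3) hold for $\pi$ and some site $a$. The sites from Step 1 give different points $z$. Hence
$$\sum_\pi\mathbb P(F_\pi)\ge\varepsilon^{-1/2}\,\mathbb P(E_I\cap\mathcal G').\tag{4.4}$$

**Step 3: recovering the site.** Suppose that $h-\phi_i\in F_{\pi_i}$ for $i=1,2$, where $\phi_i=\phi_{\pi_i}$, with sites $a_i$. We claim that $|a_1-a_2|\le6s$.

Write $D^i=D_{h-\phi_i}$ and $D'=D_h$, so that $D^i\le D'\le\omega_*D^i$. Adding $\phi_i$ does not change lengths along the $D^i$-geodesic from $x$ to $y$, and it shortens no path. So all three metrics have the same geodesic $\Gamma$, with the same parametrization.

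Suppose $a_2>a_1+6s$. Let $P$ witness $E_I$ for $D^1$, trimmed so that its endpoints are within $\varepsilon$ of $\Gamma(t_\pm)$. Join these endpoints to $\Gamma(t_\pm)$ by $D^1$-geodesics, and continue along $\Gamma$. This gives a path $\hat P$ from $x$ to $y$ of $D^1$-length at most $L+4\varepsilon$.

Take $t\in[a_1+3s,a_1+4s]$ that is $\varepsilon$-pinned for $D^1$. Some $p\in\hat P$ has $D^1(p,\Gamma(t))\le m$. Let $\tilde P$ follow $\Gamma$ to $\Gamma(t)$, then a $D^1$-geodesic to $p$, and then the rest of $\hat P$. Its $D^1$-length is at most $L+4\varepsilon+2m\le L+4m$.

Put $f=D^1(x,\cdot)$. On the part of $\tilde P$ after $\Gamma(t)$ we have $f\ge t-4m>a_1+2s$. By (4.2), $\phi_1$ vanishes on all of $\tilde P$. So the $D'$-length of $\tilde P$, and hence its $D^2$-length, is at most $L+4m$.

Since $a_2$ is a site for $D^2$, there are $b_\pm\in a_2\pm[s/5,2s/5]$ and $p_\pm\in\tilde P$ with
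$$D'(p_\pm,\Gamma(b_\pm))\le\omega_*\varepsilon^{1-2\nu}\le s/125.$$
In particular $|f(p_\pm)-a_2|\le s/2$. On the parts of $\tilde P$ not taken from $P$, either $f\le\max(t+m,t_-+\varepsilon)$ or $f\ge t_+-\varepsilon$. So $p_-$ and $p_+$ bound a segment of $P$ on which $\phi_1=0$.

This segment is a $D'$-geodesic, since $D'\ge D^1$, and it is $(s/5)$-aligned at $a_2$. Apply Lemma 4.2 to $D^2$ and $\omega=e^{\xi\phi_2}$. It gives $D^1(P,\Gamma(I))\le\varepsilon/25$, contradicting the choice of $P$. This proves the claim.

**Step 4: counting.** By Step 3 and (4.3), there are at most seven points of $\Gamma$ such that $B(z,2\rho)$ contains one of them whenever $h-\phi_\pi\in F_\pi$. For small $\nu$, there are thus at most $\varepsilon^{-1/8}$ such plans. Lemma 2.1 with $M=\varepsilon^{-1/8}$ gives
$$\sum_\pi\mathbb P(F_\pi)\le\varepsilon^{-1/4}+\varepsilon^{-dA-1+c/\nu}\le2\varepsilon^{-1/4}$$
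once $\nu$ is small enough. By (4.4), $\mathbb P(E_I\cap\mathcal G')\le2\varepsilon^{1/4}$. Sum over the at most $R\varepsilon^{-\alpha}$ intervals $I$, and add $\mathbb P(\Omega\setminus\mathcal G')\le C\varepsilon^c$. ∎

Call $\Gamma$ *$(\eta,\lambda)$-attractive* if, for all $t_-<t_+$, every geodesic passing within distance $\eta$ of both $\Gamma(t_-)$ and $\Gamma(t_+)$ contains $\Gamma[t_-+\lambda,t_+-\lambda]$.

**Proposition 4.4.** For $x\ne y$ and $\lambda,\kappa>0$, there is $\eta>0$ such that $\Gamma_{x,y}$ is $(\eta,\lambda)$-attractive with probability at least $1-\kappa$. One $\eta$ works for all the metrics $D^{(r)}_h$ and $D_{z,r}$.

*Proof.* By (T), choose $R$ with $\mathbb P(\Omega)\ge1-\kappa/2$. Choose $\eta$ so small that $\sum_{n\ge0}3(2^{-n}\eta)^\alpha\le\lambda/2$, and so that the exceptional probabilities in Lemma 4.3 for $\varepsilon=2^{-n}\eta$ sum to at most $\kappa/2$.

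We may assume $t_+-t_-\ge2\lambda$. Each application of Lemma 4.3 halves the bound on the distances from $P$ to $\Gamma(t_\pm)$, while moving $t_\pm$ inwards by at most $3\varepsilon^\alpha$. In the limit, $P$ contains two points $\Gamma(t_\pm^\infty)$ with $|t_\pm^\infty-t_\pm|\le\lambda/2$. Since $\Gamma$ is unique, $P$ contains the segment of $\Gamma$ between them.

The uniformity was explained in Section 2. The factor $e^{-\xi h_1(0)}$ is harmless, because its law does not depend on $r$. ∎

## 5. Proof of Theorem 1

Take $z=0$. Let $\mathcal U(r,\rho)$ be the event that some nontrivial arc lies on every geodesic from $B(0,\rho r)$ to $\partial B(0,4r)$. We first find $\rho>0$ with $\inf_r\mathbb P(\mathcal U(r,\rho))>0$. It is enough to treat $\mathcal U(1,\rho)$ uniformly over the metrics $D^{(r)}$, which we denote by $D$.

Let $\Gamma=\Gamma_{0,4e_1}$, of length $L$, and let $\Sigma=\{3\le|u|\le5\}$. By (T) and Proposition 4.4, we can choose $T$ and $R$, then $\eta<T/10$, and then a dyadic $\rho<1/4$, so that with probability at least $1/2$:

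- $D(0,\partial B(0,1))\ge3T$, $L\le R$ and $\Gamma\subset B(0,R)$;
- each point of $\partial B(0,4)$ is joined to $4e_1$ by a path in $\Sigma$ of length at most $R$;
- $\Gamma$ is $(\eta,T/3)$-attractive;
- $D(u,v)\le\eta$ whenever $u\in B(0,R)$ and $|u-v|\le2\rho$.

On this event let $\phi=M\sum_q\chi_q$, summed over the dyadic cubes of side $\rho$ meeting $\Sigma\cup\Gamma[T,L]$. Here $M>0$ is a constant with $2Re^{-\xi M}\le T/2$.

Let $P$ be a $D_{h-\phi}$-geodesic from $B(0,\rho)$ to $\partial B(0,4)$. Comparison with the route along $\Gamma$ shows that its length is at most $\eta+3T/2$. Up to its first point $p$ in $\operatorname{supp}\phi$, it is a $D$-geodesic. Thus $D(0,p)<3T$, so $p\in B(0,1)$. It follows that $p$ is within $D$-distance $\eta$ of $\Gamma[T,L]$. By attraction, $P\supset\Gamma[T/3,2T/3]$.

So with probability at least $1/2$, we have $h-\phi\in\mathcal U(1,\rho)$ for some $\phi$ in a fixed finite family. Now (2.1) gives the uniform lower bound.

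Consequently, the event $\mathcal U$ that $\mathcal U(r_k,\rho)$ holds for infinitely many $k$ has positive probability. Short geodesics near 0 stay near 0. So $\mathcal U$ is invariant under adding smooth functions that are constant near 0.

The Cameron–Martin space of $h$ modulo constants is the completion of $C_c^\infty$ in the scale-invariant norm $(\int|\zeta|^d|\hat f|^2)^{1/2}$. Functions constant near 0 are dense in it, because $(f-f(0))\chi_{B(0,t)}$ has norm $O(t)$ for $f\in C_c^\infty$. An event invariant under a dense subspace of Cameron–Martin shifts has probability 0 or 1 [B, Section 2.5]. Hence $\mathbb P(\mathcal U)=1$, which proves the theorem. ∎

## 6. Proof of Theorem 2

We pass from typical geodesics to all geodesics by inserting shortcuts.

### Gates

Let $\phi\ge0$ be smooth. A metric $\mathfrak d$ has a *gate* at $(z,r)$, with function $\phi$ and width $\eta$, if there are rational points $u\ne v$, compact sets $K_-\ni u$ and $K_+\ni v$, and a nontrivial arc $\gamma$ with the following properties. Write $\ell=\mathfrak d(u,v)$ and $N_\pm=\{\mathfrak d(\cdot,K_\pm)\le\eta\}$.

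- **(G1)** The closed $\mathfrak d$-ball $\mathcal B$ of radius $3\ell$ about $u$ lies in $B(z,6r)$.
- **(G2)** $\operatorname{supp}\phi\subset K_-\cup K_+$ and $\operatorname{diam}_{\mathfrak d}N_\pm\le0.4\ell$.
- **(G3)** Every $\mathfrak d$-geodesic from $N_-$ to $N_+$ contains $\gamma$.
- **(G4)** $(e^{-\xi\phi}\cdot\mathfrak d)(u,v)\le0.4\ell$.

Note that $N_-\cap N_+=\emptyset$ and $\ell\ge\eta$. A geodesic *visits* the gate if it passes within distance $\ell/100$ of both $u$ and $v$.

**Lemma 6.1.** Let $\mathfrak d'$ be a continuous length metric whose lengths in $B(z,10r)$ agree with those of $e^{-\xi\phi}\cdot\mathfrak d$. For both $\mathfrak d$ and $\mathfrak d'$, geodesics between points of $N_-\cup N_+$ stay in $\mathcal B$. Every $\mathfrak d'$-geodesic at $\mathfrak d'$-distance less than $\eta$ from both $K_-$ and $K_+$ contains $\gamma$.

*Proof.* In either metric, points of $N_-\cup N_+$ are at distance at most $1.8\ell$. A path between them that leaves $\mathcal B$ has length at least $3.2\ell$ outside $N_-\cup N_+$. This proves the first claim.

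A geodesic as in the second claim meets both $N_-$ and $N_+$. It therefore contains a segment from one to the other whose interior avoids both. This segment has the same length in the two metrics. By the first claim, $\mathfrak d'\le\mathfrak d$ at its endpoints. So it is a $\mathfrak d$-geodesic, and (G3) applies. ∎

**Lemma 6.2.** There are $T,\eta>0$, a dyadic $\theta_1\in(0,1)$, and a finite family $\Phi\subset C_c^\infty$, such that for every $z,r$ the metric $\mathfrak d=D_{z,r}$ satisfies the following with probability at least $1-\kappa_0$.

1. For $u\in B(0,8)$, we have $\mathfrak d(u,v)>10T$ if $|u-v|\ge1$, and $\mathfrak d(u,v)\le T/1000$ if $|u-v|\le\theta_1$.
2. Every pair $u,v\in\theta_1\mathbb Z^d\cap B(0,5)$ with $T/2\le\mathfrak d(u,v)\le2T$ is the pair of a gate at $(0,1)$, with width $\eta$ and function in $\Phi$.

*Proof.* Choose $T$ and then $\theta_1$ by (T). By Proposition 4.4, choose $\eta<T/1000$ so that, with high probability, the finitely many geodesics $\Gamma_{u,v}$ are all $(2\eta,T/100)$-attractive. Then choose a dyadic $\theta_2$ so that, with high probability, points of $B(0,8)$ at distance at most $2\theta_2$ are at $\mathfrak d$-distance at most $\eta$.

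Given $u,v$, take the dyadic cubes $q$ of side $\theta_2$ meeting the first or last third of $\Gamma_{u,v}$. Let $K_-$ and $K_+$ be the corresponding unions of the cubes $3q$. Put
$$\phi=\xi^{-1}(\log20)\sum_q\chi_q,\qquad\gamma=\Gamma_{u,v}[0.4\ell,0.6\ell].$$
Item 1 gives (G1). The sets $N_\pm$ lie within $2\eta$ of the outer thirds, which gives (G2) and, by attraction, (G3). The new length of $\Gamma_{u,v}$ is at most $\ell/3+\ell/30$, which gives (G4). Only finitely many functions $\phi$ can occur. ∎

For $r=r_j$ and $z\in\Lambda_j$, the events of Lemma 6.2 are local. Indeed, on the event in item 1, all distances and geodesics involved are determined by the internal metric on the open cube of radius $10r$.

### Every geodesic is caught

Fix $R$. For large $k$ put $r=r_{k'}$ and $\delta=r^{A+2}$. Call a geodesic $P$ *caught* if there is a nontrivial arc $\gamma$ such that

- $\gamma$ lies on a geodesic with rational endpoints and diameter at most $20r$;
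- $\gamma$ lies on every geodesic passing within distance $\delta$ of every point of $P$, and in particular on $P$.

**Lemma 6.3.** Almost surely, for all large $k$, every geodesic in $B(0,R)$ of diameter at least $r^{1/4}$ is caught.

*Proof.* **Step 1: many gates.** Apply Lemma 3.1 to the events of Lemma 6.2, and also assume $\mathcal G(R+1,r^{1/4})$. The failure probabilities are summable in $k$. Let $E_k$ be the event that both hold and some geodesic $P$ as in the statement is not caught.

Such a $P$ contains at least $cr^{1/4}/r_k$ arcs of diameter at least $r_k$, at mutual distance at least $r_k$. Each arc contains a point $o\in B(z,3r)$, where $z\in\Lambda_{k'}$ and the event of Lemma 6.2 holds at $(z,r)$.

Follow $P$ from $o$ for $D$-length $Tw(z,r)$, in a direction in which it eventually leaves $B(z,5r)$. Approximate the two ends of this segment by lattice points, using item 1. Item 2 then shows that $P$ visits a gate at $(z,r)$, with function $\phi_z=\phi((\cdot-z)/r)$ for some $\phi\in\Phi$. By item 1 and (d), its width is $\eta w(z,r)\ge cr^A\ge r^{A+1}$.

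By pigeonholing, at least $r^{-1/2}$ of these points $z$ have the same $\phi$ and lie in the same class modulo $30r\mathbb Z^d$. By (d), the endpoints of $P$ are within $D$-distance $\delta$ of points $x,y\in\delta^A\mathbb Z^d\cap B(0,R+1)$. Call $(x,y,\phi,\text{class})$ a *label*. There are at most $r^{-C_0}$ labels, where $C_0=2dA(A+2)+1$.

Fix a label and an integer $n>2C_0+6$. For an $n$-element subset $S$ of the class in $B(0,R+1)$, put $\phi_S=\sum_{z\in S}\phi_z$. Let $F_S$ be the event that

- each $z\in S$ carries a gate with function $\phi_z$ and width at least $r^{A+1}$;
- some uncaught geodesic, with endpoints within distance $\delta$ of $x$ and $y$, visits all these gates.

**Step 2: at most one $S$ satisfies $h+\phi_S\in F_S$.** Suppose $S_1\ne S_2$ both do. Put $D^i=D_{h+\phi_{S_i}}$, and let $P_i$ be the uncaught $D^i$-geodesic. For $z$ belonging to exactly one $S_i$, let $\ell_z$ be the distance $\ell$ of its gate in $D^i$. We modify $P_1$ in two ways.

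First let $z\in S_2\setminus S_1$. Lemma 6.1 applies with $\mathfrak d=D^2$ and $\mathfrak d'=D^1$. The geodesic $P_1$ cannot meet both $K_-$ and $K_+$. If it did, it would be caught, because $\delta$ is smaller than the width and the $D^1$-geodesic from $u$ to $v$ also contains $\gamma$. If $P_1$ meets one of these sets, replace the part between its first and last visits by a $D^2$-geodesic. This adds at most $0.4\ell_z$ to the length.

Next let $z\in S_1\setminus S_2$. Since $P_1$ visits this gate, it has a segment of $D^1$-length between $0.98\ell_z$ and $1.02\ell_z$, with endpoints within $\ell_z/100$ of $u$ and $v$. By (G4), we can replace it by a path of $D^2$-length at most $0.42\ell_z$. This saves at least $0.5\ell_z$.

These replacements take place in the disjoint cubes $B(z,10r)$. On the rest of $P_1$, the functions $\phi_z$ with $z\in S_2\setminus S_1$ vanish, so $D^2$-length is at most $D^1$-length there. Using $D^2\le CD^1$ to connect the endpoints to $x$ and $y$, we obtain
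$$D^2(x,y)\le D^1(x,y)+C\delta+0.4\sum_{z\in S_2\setminus S_1}\ell_z-0.5\sum_{z\in S_1\setminus S_2}\ell_z.$$
Adding the symmetric inequality gives $0.1\sum_{z\in S_1\triangle S_2}\ell_z\le2C\delta$. This is impossible for large $k$, since $\ell_z\ge r^{A+1}$ and $\delta=r^{A+2}$.

**Step 3: counting.** We have $\|\phi_S\|\le Cn$, and the number of sets $S$ is polynomial in $1/r$. Lemma 2.1, with shifts $-\phi_S$ and $M=1/r$, gives $\sum_S\mathbb P(F_S)\le2/r$. Summing over labels and using Step 1,
$$\binom{\lceil r^{-1/2}\rceil}{n}\,\mathbb P(E_k)\le2r^{-C_0-1}.$$
Thus $\mathbb P(E_k)\le r$ for large $k$, and Borel–Cantelli finishes the proof. ∎

### Conclusion

Let $U\subset B(0,R)$. Almost surely, (d) holds in $B(0,R+1)$ for some $r_*>0$. Given small $\varepsilon$, take the largest $k$ with $r^{A+2}\ge\varepsilon$. Then $r\le C\varepsilon^{1/(A+2)}$. Put $\lambda=r^{1/(4A)}$.

Let $P,P'$ be as in Theorem 2, with $L\ge4\lambda$. By (d), the segments $P[0,\lambda]$ and $P[L-\lambda,L]$ have diameter at least $r^{1/4}$, so both are caught. Hence they contain points $p_i=\Gamma_i(t_i)\in P'$, $i=1,2$, where $t_i$ is rational and $\Gamma_i$ has rational endpoints and diameter at most $20r$.

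By (d), $\operatorname{diam}_D\Gamma_i<\lambda$, so neither $\Gamma_i$ meets $P[2\lambda,L-2\lambda]$. Lemma 2.2(ii), applied to all rational data, shows that
$$P[2\lambda,L-2\lambda]\ \text{ lies on every geodesic from }p_1\text{ to }p_2.\tag{6.1}$$
In particular it lies on $P'$. Theorem 2 follows for any $b<1/(4A(A+2))$. ∎

## 7. Proof of Theorem 3

Let $\mathcal C$ be the countable set of points $\Gamma_{u,v}(t)$ with $u,v,t$ rational. Choose one geodesic between each pair of points of $\mathcal C$. By (6.1), with $\lambda\to0$, these geodesics cover the frame. This proves the first assertion.

For the second, we extend the distance-difference argument of [BGH]. Take a $d$-simplex $\Delta$ in the given open set, with facets $F_0,\dots,F_d$. Define the Lipschitz map
$$f:(\Delta,D)\to\mathbb R^d,\qquad f(z)=\big(D(z,F_i)-D(z,F_0)\big)_{i=1}^d.$$
The facets have no common point, so $\mu=\min_{z\in\Delta}\max_iD(z,F_i)>0$.

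Let $s\in\mathbb R^d$ with $|s|<\mu/2$, and put $s_0=0$. The closed sets
$$V_i=\Big\{z\in\Delta:\ D(z,F_i)-s_i=\max_j\big(D(z,F_j)-s_j\big)\Big\}$$
cover $\Delta$, and $V_i\cap F_i=\emptyset$. By the Knaster–Kuratowski–Mazurkiewicz lemma, such sets have a common point $z$. This point lies on no facet and satisfies $f(z)=s$.

Choose a shortest path from $z$ to each facet. Suppose the paths to $F_i$ and $F_j$, $i\ne j$, meet at a point $z'\ne z$. By the triangle inequality, $D(\cdot,F_i)-D(\cdot,F_j)$ equals $s_i-s_j$ along either path from $z$ to $z'$. By Lemma 6.3, that segment contains a point of $\mathcal C$. So $s$ lies in a countable union of hyperplanes that does not depend on $s$.

Thus almost every $s$ with $|s|<\mu/2$ is the image under $f$ of a $(d+1)$-star in $\Delta$. Since $f$ is Lipschitz, these stars have positive $d$-dimensional Hausdorff measure. ∎
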